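\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Scalar curvature and $S^1$--manifolds with fixed points]
{Positive scalar curvature on 4--dimensional $S^1$--manifolds with fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth closed oriented 4--manifold which has a circle action
with a fixed point acquires a metric of positive scalar curvature after a single
blowup. This strengthens Baldridge's vanishing theorem for the Seiberg--Witten
invariants. We also determine when the blowup is unnecessary: exactly when the
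orbit space is a good orbifold, and up to finite covers for every action with a
fixed point. In particular, every such 4--manifold of nonzero signature has a
metric of positive scalar curvature.
\end{abstract}

\maketitle

\section{Introduction}

Two questions about circle actions on 4--manifolds are studied here. The first
asks for a geometric reason why a fixed point should kill the Seiberg--Witten
invariants. The second asks which 4--manifolds with circle symmetry carry a
Riemannian metric of positive scalar curvature; we call such manifolds
\emph{psc}. Throughout, $X$ is a smooth, closed, connected, oriented
4--manifold, $\widetilde X$ is its universal cover, and circle actions are
smooth and effective.

In the 1970s Fintushel classified circle actions on 4--manifolds by their orbit
data \cite{Fin}. In 1994 Witten observed that the Seiberg--Witten invariants of
a psc manifold with $b_+>1$ vanish \cite{Wit}. In 2002 Baldridge proved that
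they also vanish if $b_+>1$ and there is a circle action with a fixed point
\cite{Bal}; his method is to find an essential sphere of nonnegative square.
In 2016 Wiemeler showed that a fixed component of codimension two produces an
invariant metric of positive scalar curvature \cite{Wie}. He also treated
arbitrary fixed sets in dimensions five and higher, under a spin condition on
the universal cover. In dimension four that argument gives a metric only after
summing with an $S^2$--bundle over $S^2$, an operation which destroys the
Seiberg--Witten invariants whether or not there is an action.

At a fixed point the circle acts on the tangent space by
$t(z,w)=(t^az,t^bw)$ with $\gcd(a,b)=1$. The numbers $|a|$ and $|b|$ are the
\emph{weights} of the point. A point on a fixed surface has weights $0$ and $1$,
and $0$ counts as even. Our main result is the following.

\begin{theorem}\label{thm:main}
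If $X$ has a circle action with a fixed point, then $X\#\CPb$ and $X\#\CP$ are
both psc. If some fixed point has an even weight, then $X$ itself is psc.
\end{theorem}

When $b_+>1$, Witten's observation applied to $X\#\CPb$, together with the
blowup formula \cite{FS}, gives back Baldridge's vanishing theorem. His theorem
that a symplectic $X$ of this kind is rational or ruled follows in the same way,
because psc symplectic 4--manifolds are rational or ruled \cite{Liu}. The
conclusion of Theorem~\ref{thm:main} does not follow from his conclusions: the
manifold $T^4\#(S^2\times S^2)$ has vanishing invariants and an essential sphere
of square zero, but none of its blowups is psc \cite{SY}.

Blowing up fixed points repeatedly creates a fixed surface (compare \cite{PW}),
so Wiemeler's theorem already gives a metric after a number of blowups that
depends on the action. Theorem~\ref{thm:main} says that one blowup, of either
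orientation, is enough. The metrics are obtained by changing the action, and
need not be invariant under the given one.

To decide when no blowup is needed we use a little more orbit data. Let
$h\in\pi_1(X)$ be the class of a principal orbit. It is central, and we put
\[
\Gamma=\pi_1(X)/\langle h\rangle .
\]
If there is a fixed point, then $h=1$ and $\Gamma=\pi_1(X)$. The orbits with
nontrivial finite isotropy sweep out spheres, which pass through fixed points,
and tori, which do not. We call the latter \emph{exceptional tori}. An orbit $c$
on an exceptional torus with isotropy $\Z_m$ satisfies $c^m=h$, so its order $d$
in $\Gamma$ divides $m$. We call $m/d$ the \emph{defect} of the torus, and we
call the action \emph{good} if all defects equal $1$. This says that the orbit
space, made singular along the images of the exceptional tori, is a good
orbifold. Every action without exceptional tori is good, and in particular so is
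every semifree action.

\begin{theorem}[General Criterion]\label{thm:general}
Let the circle act on $X$.
\begin{enumerate}
\item Suppose the action is good, with or without fixed points. Then $X$ is psc
if and only if some fixed point has an even weight or $\Gamma$ is virtually free.
\item Suppose the action has a fixed point, and is not necessarily good. Then
some finite cover of $X$ is psc if and only if some fixed point has an even
weight, or $\widetilde X$ is not spin, or $\pi_1(X)$ is virtually free.
\end{enumerate}
\end{theorem}

For free actions, part (1) says that a circle bundle over a closed oriented
3--manifold is psc exactly when its base is. He proved this for homotopically
nontrivial fibers \cite{He}, and Bolotov treated an example with null--homotopic
fiber \cite{Bol}; see also the remarks in \cite{KS}. The obstruction that we use
is the mod $2$ index argument of Bolotov and Dranishnikov \cite{Bol,BD}. What
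we add is that it survives the presence of fixed points with odd weights, and
that it is the only obstruction in the situations of Theorem~\ref{thm:general}.
It shows that Theorem~\ref{thm:main} is sharp.

\begin{corollary}\label{cor:sharp}
There is an $X$ with $b_+=3$ which has a semifree circle action with two fixed
points, and which has no psc finite cover.
\end{corollary}

In the other direction, the topology of $X$ alone often guarantees a metric.
Write $\sigma$ for the signature and $\chi$ for the Euler characteristic.

\begin{corollary}\label{cor:top}
Suppose $X$ admits a circle action. If $\sigma(X)\neq0$, or if
$\chi(X)\notin\{0,2\}$ and $\widetilde X$ is not spin, then $X$ is psc.
\end{corollary}

Wiemeler proved the first assertion for semifree actions, and an analogue of the
second in dimensions at least five \cite{Wie}. One point is not settled by our
results. It concerns only actions that have odd weights and are not good.

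\begin{question}
In part (2) of Theorem~\ref{thm:general}, can ``some finite cover of $X$'' be
replaced by ``$X$''?
\end{question}

\section{Proofs}

Call an action \emph{reduced} if each of its fixed points, if it has any, has
weights $(1,1)$. All of the results above rest on the following topological
statement.

\begin{theorem}\label{thm:reduce}
Suppose the circle acts on $X$ with a fixed point.
\begin{enumerate}
\item[(a)] Both $X\#\CPb$ and $X\#\CP$ admit circle actions with a fixed surface.
\item[(b)] If some weight is even, then $X$ admits a circle action with a fixed
surface.
\item[(c)] If all weights are odd, then $X$ admits a reduced action which has a
fixed point, has the same exceptional tori as the given action, and agrees with
the given action near them.
\end{enumerate}
\end{theorem}

Parts (a) and (b) give Theorem~\ref{thm:main} at once, by \cite[Theorem 1.1]{Wie}:

\begin{theorem}[Wiemeler]\label{thm:W}
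A closed connected manifold with an effective circle action whose fixed set has
a component of codimension two carries an invariant metric of positive scalar
curvature.
\end{theorem}

We also use the theorem of Gromov--Lawson \cite{GL} and Schoen--Yau \cite{SY}
that surgery in codimension at least three preserves the psc property, and its
equivariant version \cite{BB}. In dimension four this covers surgery on circles.
Next we recall the local structure of a circle action (compare \cite{Fin}).

\begin{enumerate}
\item \emph{Exceptional orbits.} Since $X$ is oriented, an orbit with isotropy
$\Z_m$, $m\ge2$, has a neighborhood $S^1\times D^3$, $D^3\subset\C\times\R$, on
which
\begin{equation}\label{eq:slice}
t(z,w,s)=(t^mz,t^\beta w,s),\qquad \gcd(m,\beta)=1 .
\end{equation}
Hence the orbit lies on a closed surface on which $S^1/\Z_m$ acts freely away
from the fixed points. This surface is a torus, or a sphere with two fixed points.

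\item \emph{Invariant spheres.} Let $S$ be an invariant sphere which the circle
rotates with speed $m\geq1$ about poles $p$ and $q$. Once oriented, its normal
bundle is an equivariant complex line bundle, with integer weights $n_p$ and
$n_q$ over the poles. Trivialize it equivariantly over the two hemispheres. The
clutching function satisfies $g(t^mz)=t^{\pm(n_p-n_q)}g(z)$. Therefore $m$
divides $n_p-n_q$, and the pair $(n_p,n_q)$ determines the equivariant bundle.

\item \emph{The twist.} Let $R\colon S^1\to SO(3)$ be rotation about the
vertical axis. On $S^2\times D^2$ define the action
\[
\alpha_{k,n}(t)(x,w)=(R(t^k)x,\;t^nw).
\]
The diffeomorphism $\tau(x,w)=(R(w)x,w)$ of $S^2\times S^1$ satisfies
\begin{equation}\label{eq:twist}
\tau\circ\alpha_{k,n}(t)=\alpha_{k+n,n}(t)\circ\tau .
\end{equation}
The two framings of a circle in a 4--manifold differ by $\tau$.

\item \emph{Signs.} At an isolated fixed point $p$, use oriented coordinates and
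put $\epsilon(p)=\operatorname{sign}(a_pb_p)$. If the fixed set is finite,
possibly empty, then it has $\chi(X)$ points, and localization \cite{AB2,AS} gives
\[
\sum_p\frac1{a_pb_p}=0,\qquad \sum_p\epsilon(p)=\sigma(X).
\]
A reduced action thus has equally many fixed points of each sign, and then
$\sigma(X)=0$.
\end{enumerate}

The proof of Theorem~\ref{thm:reduce} is an induction that attacks the largest
weight. This device and the regluing in Case 2 below are due to Pao \cite{Pao},
who used them for homotopy 4--spheres. The regluing is also used in \cite{Bal},
and Jang \cite{Jang} runs the same induction on fixed point data.

\begin{proof}[Proof of Theorem~\ref{thm:reduce}]
Choose an invariant complex structure on the tangent space at a fixed point $p$,
and blow up $p$ in linear coordinates. This gives an action on $X\#\CPb$ if the
complex orientation agrees with that of $X$, and on $X\#\CP$ otherwise.

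If $p$ lies on a fixed surface, both orientations are available, because we may
conjugate the complex structure on the tangent plane of the surface. The proper
transform of the surface is still fixed. So the theorem holds for actions with a
fixed surface.

If the action is reduced, there are fixed points of both signs. At each, take
the complex structure for which the circle acts by scalar multiplication. It
induces the orientation of $X$ exactly when $\epsilon(p)=1$, and the exceptional
curve of the blowup is fixed. This proves (a). Part (b) is vacuous and (c) is
trivial.

For the remaining actions the fixed set is finite, and we induct on the sum $W$
of all the weights. Let $m\ge2$ be the largest weight, attained at $p$. The
component $S$ of the fixed set of $\Z_m$ through $p$ is a sphere rotated with
speed $m$; call its other pole $q$. The numbers $|n_p|$ and $|n_q|$ are weights
prime to $m$, so they lie strictly between $0$ and $m$. Since $m$ divides
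$n_p-n_q$, there are two cases.

\smallskip
\emph{Case 1: $|n_p-n_q|=m$.} Let the circle act on $\C^2$ by
$(t^{n_p}z,t^{n_q}w)$ and blow up the origin. The exceptional curve is rotated
with speed $m$ and has normal weights $n_p$ and $n_q$. By item (2), a
neighborhood of $S$ is equivariantly diffeomorphic to a neighborhood of this
curve, possibly reversing orientation. So we can blow $S$ down equivariantly.
Thus $X$ is $X'\#\CP$ or $X'\#\CPb$, where $X'$ has an action with a finite
nonempty fixed set and total weight $W-2m$. Part (a) for $X'$ gives an action on
$X$ with a fixed surface, and (a) and (b) for $X$ follow. Part (c) is vacuous,
since $m$, $n_p$, $n_q$ cannot all be odd.

\smallskip
\emph{Case 2: $n_p=n_q=n$.} Reversing the normal orientation if necessary, we
have $0<n<m$. A thin neighborhood of $S$ misses the exceptional tori and is
$S^2\times D^2$ with the action $\alpha_{m,n}$. The loop $R^{-2}$ is
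null--homotopic in $SO(3)$. Choose a smooth $\rho\colon D^2\to SO(3)$ with
$\rho(w)=R(w/|w|)^{-2}$ near the boundary, and put $\Phi(x,w)=(\rho(w)x,w)$.
By \eqref{eq:twist}, the action $\Phi^{-1}\alpha_{m-2n,n}\Phi$ agrees with
$\alpha_{m,n}$ near the boundary. Substituting it for $\alpha_{m,n}$ gives a new
smooth action on the same manifold $X$.

If $m=2n$, the new action fixes $S$, and $m$ is even, so we are done. Otherwise
the only change in the fixed point data is that the weights $(m,n)$ at two
points become $(|m-2n|,n)$. This preserves parities and lowers $W$. Every
exceptional orbit in $S^2\times D^2$ lies on the core sphere or on one of the two
polar disks, and each of these contains a fixed point. So the exceptional tori
are unchanged. The induction hypothesis for the new action now gives (a), (b)
and (c).
\end{proof}

We turn to Theorem~\ref{thm:general}. The replacement in
Theorem~\ref{thm:reduce}(c) changes neither $\Gamma=\pi_1(X)$ nor the defects, so
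it remains to study reduced actions.

The orbit space $\pi\colon X\to Y$ of a reduced action is a closed oriented
3--manifold. Near a fixed point $\pi$ is the cone on the Hopf map, and on the
slice $z=1$ of \eqref{eq:slice} it is $(w,s)\mapsto(w^m,s)$. The exceptional tori
project to a link $K=K_1\cup\dots\cup K_r$. Let $c_i$ be an orbit over $K_i$,
$m_i$ the order of its isotropy group, $\delta_i$ the defect, and $\mu_i$ a
meridian of $K_i$. Away from the fixed points, whose removal does not affect
fundamental groups, $X$ is an orbifold circle bundle. Its homotopy sequence
identifies $\Gamma$ with the orbifold fundamental group,
\begin{equation}\label{eq:group}
\Gamma=\pi_1(Y\setminus K)/\langle\!\langle\mu_1^{m_1},\dots,\mu_r^{m_r}\rangle\!\rangle,
\end{equation}
and $c_i$ and $\mu_i$ generate conjugate subgroups of $\Gamma$.

We need the following form of the geometrization of 3--orbifolds
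\cite{BLP,BMP,KL}. A $0$--surgery removes two copies of $D^3/G$ and identifies
the resulting boundaries.

\begin{theorem}[Geometrization]\label{thm:orb}
Let $\mathcal O$ be a closed connected orientable 3--orbifold whose local groups
inject into $\pi_1^{\rm orb}(\mathcal O)$. Then $\mathcal O$ has a finite regular
cover which is a manifold. Moreover, $\mathcal O$ is obtained by $0$--surgeries
from finitely many closed orbifolds whose fundamental groups inject into
$\pi_1^{\rm orb}(\mathcal O)$, each of which is either an isometric quotient of
the round $S^3$ or finitely covered by an aspherical manifold.
\end{theorem}

Three lemmas describe reduced actions.

\begin{lemma}\label{lem:surgery}
Suppose $X$ has a reduced action with $2j$ fixed points, and let $1\le k\le j$.
Then $X$ is obtained by surgery on $k$ principal orbits from a manifold $X'$
having a reduced action with $2(j-k)$ fixed points. The two actions have the
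same exceptional tori, the same group $\Gamma$ and the same defects. If the
framing of one of these surgeries is changed, the result admits an action with a
fixed sphere.
\end{lemma}

\begin{proof}
In $Y\setminus K$ choose $k$ disjoint arcs, each joining the images of two fixed
points of opposite signs, radial near its ends, and missing the other fixed
points. The preimage of each arc is a smooth sphere rotated with speed $1$.
Orient it so that its tangent weights are $1$ at $p$ and $-1$ at $q$, and orient
the normal bundle compatibly with $X$. Then $\epsilon(p)=n_p$ and
$\epsilon(q)=-n_q$, so $n_p=n_q=\pm1$. Hence the sphere has a neighborhood
$S^2\times D^2$ with the action $\alpha_{1,1}$.

By \eqref{eq:twist}, $\tau^{-1}$ carries the boundary action to $\alpha_{0,1}$,
which extends freely over $D^3\times S^1$. Replace each $S^2\times D^2$ by
$D^3\times S^1$ in this way to get $X'$. Then $X$ is the result of surgery on
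the core orbits, and $\pi_1(X)=\pi_1(X')/\langle h\rangle$. This identifies the
groups $\Gamma$ and the classes $c_i$. With the other framing the action extends
over $S^2\times D^2$ as $\alpha_{0,1}$, which fixes $S^2\times\{0\}$.
\end{proof}

\begin{lemma}\label{lem:cover}
A reduced action on $X$ lifts to a finite cover $X_1$ in which the orbits over
$c_i$ have isotropy of order $\delta_i$, and whose orbit space $Y_1$ has
fundamental group isomorphic to a subgroup of finite index in $\Gamma$.
\end{lemma}

\begin{proof}
Let $d_i=m_i/\delta_i$ be the order of $\mu_i$ in $\Gamma$. Consider the orbifold
with underlying space $Y$ in which $K_i$ is labeled $d_i$. The relations
$\mu_i^{d_i}=1$ hold in $\Gamma$ and imply those in \eqref{eq:group}. So this
orbifold has fundamental group $\Gamma$, and its local groups inject. By
Theorem~\ref{thm:orb} there is a normal subgroup $\Gamma_1$ of finite index such
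that each $c_i$ has order $d_i$ in $\Gamma/\Gamma_1$.

Let $X_1$ correspond to the preimage of $\Gamma_1$ in $\pi_1(X)$. This preimage
contains $h$, so the action lifts, and the lifted action is reduced. An orbit
over $c_i$ covers $c_i$ with degree $d_i$. It therefore has isotropy of order
$\delta_i$, and it is trivial in $\pi_1(X_1)/\langle h\rangle=\Gamma_1$. Thus all
meridians in the presentation \eqref{eq:group} for $X_1$ are trivial, and
$\Gamma_1=\pi_1(Y_1)$.
\end{proof}

We frame the normal bundle of a principal orbit $\pi^{-1}(y)$ by pulling back a
basis of $T_yY$. A spin structure on $X$ then induces one on the orbit.

\begin{lemma}\label{lem:spin}
Consider a reduced action on $X$.
\begin{enumerate}
\item[(a)] If all $m_i$ are odd, then $X$ has a spin structure which induces the
nonbounding spin structure on principal orbits.
\item[(b)] If there is a fixed point, then $\widetilde X$ is spin if and only if
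all defects are odd.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose a spin structure on $Y$. On the union of the principal orbits we have
$TX\cong\R\oplus\pi^*TY$, so the spin structure pulls back. Along an orbit, the
frame consisting of the tangent vector and a pulled back basis lifts to a closed
loop in the spin bundle. So the orbit inherits the trivial double cover, which
is the nonbounding structure.

It remains to extend across the exceptional tori, since the fixed points have
codimension four. A spin structure on a punctured normal disk extends over the
center exactly when the polar frame along a small circle does \emph{not} lift to
a closed loop. In $Y$, then, the polar frame along $\mu_i$ does not lift to a
closed loop. The map $(w,s)\mapsto(w^{m_i},s)$ takes the polar frame along a
meridian of the torus, up to homotopy, to the $m_i$--fold iterate of the polar
frame along $\mu_i$. As $m_i$ is odd, this does not lift to a closed loop either.
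So the spin structure extends.

(b) If the defects are odd, then the cover $X_1$ of Lemma~\ref{lem:cover} is spin
by (a), and so is $\widetilde X$.

For the converse we use the argument of Atiyah and Bott \cite{AB1}. Since $h=1$,
the action lifts to $\widetilde X$, where the orbits over $c_i$ have isotropy of
order $\delta_i$. Suppose $\widetilde X$ is spin. Its spin structure is unique,
so the involution $-1\in S^1$ lifts to it. The square of the lift is a constant
$\pm1$, because $\widetilde X$ is connected. At a fixed point of weights $(1,1)$
the lift acts as $\pm e_1e_2e_3e_4$, with square $1$. If some $\delta_i$ were
even, the involution would also fix a surface. There the lift would act as
$\pm e_1e_2$, with square $-1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
If some weight is even, then $X$ is psc by Theorem~\ref{thm:main} and both parts
hold. So assume that all weights are odd. By Theorem~\ref{thm:reduce}(c) we may
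take the action to be reduced.

\smallskip
\emph{Nonexistence.} We claim that $X$ is not psc if all defects are odd and
$\Gamma$ is not virtually free.

Take $X_1$ and $Y_1$ from Lemma~\ref{lem:cover}, and give $X_1$ the spin
structure of Lemma~\ref{lem:spin}(a). A prime closed oriented 3--manifold is
aspherical, or is $S^1\times S^2$, or has finite fundamental group, and a free
product of finitely many finite and infinite cyclic groups is virtually free.
Since $\pi_1(Y_1)$ is not virtually free, $Y_1$ has an aspherical summand $N$.
Compose $X_1\to Y_1$ with the map $Y_1\to N$ that collapses the other summands.
The preimage of a suitable regular value is a single principal orbit, carrying
the nonbounding spin structure. By Lemma~\ref{lem:index} below, $X_1$ is not psc.
Hence neither is $X$.

The claim gives the ``only if'' direction of (1). For that of (2), suppose that
there is a fixed point, $\widetilde X$ is spin, and $\pi_1(X)$ is not virtually
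free. Every finite cover of $X$ inherits a reduced action with these three
properties. Its defects are odd by Lemma~\ref{lem:spin}(b), so the claim applies
to it.

\smallskip
\emph{Existence in (1).} Suppose the action is good and $\Gamma$ is virtually
free. By Lemma~\ref{lem:surgery} and the surgery theorem, we may assume that
there are no fixed points. Then Theorem~\ref{thm:orb} applies to the orbifold
$\mathcal O=X/S^1$. A virtually free group does not contain the fundamental group
of a closed aspherical 3--manifold, so all the pieces of $\mathcal O$ are
spherical. The Gromov--Lawson construction for $0$--surgeries is equivariant
under the local groups \cite{BB}, so $\mathcal O$ has an orbifold metric $g$ of
positive scalar curvature.

Choose an invariant 1--form $\theta$ on $X$ that equals $1$ on the generator of
the action. Then $\pi^*g+\varepsilon^2\theta^2$ is a smooth metric on $X$. By
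O'Neill's formula its scalar curvature is
$\pi^*\mathrm{scal}_g-O(\varepsilon^2)$, which is positive for small
$\varepsilon$. This proves (1).

\smallskip
\emph{Existence in (2).} Suppose there is a fixed point, and that $\widetilde X$
is not spin or $\pi_1(X)$ is virtually free. These hypotheses pass to finite
covers. We will find a finite cover that has a good action.

Fundamental groups of closed 3--manifolds are residually finite and virtually
torsion free \cite{AFW}. By Lemma~\ref{lem:cover}, we may therefore pass to a
finite cover and assume that $\pi_1(X)$ is residually finite and torsion free.
Then all $c_i$ and $\mu_i$ are trivial in $\Gamma$, and
$\pi_1(X)=\Gamma=\pi_1(Y)$.

No $K_i$ is null--homotopic in $Y$. Otherwise the linking number with $K_i$
modulo $m_i$ would define, by \eqref{eq:group}, a homomorphism
$\Gamma\to\Z_{m_i}$ sending $\mu_i$ to $1$. So each $K_i$ has infinite order, and
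there is a finite quotient $G$ of $\pi_1(X)$ in which each $K_i$ has order greater
than $r$. The corresponding cover has at least $2|G|$ fixed points, and the
number of its exceptional tori is
\[
\sum_{i=1}^r \frac{|G|}{\operatorname{ord}_G(K_i)}<|G| .
\]
After passing to this cover, we may assume that $X$ has $2j$ fixed points and $r$
exceptional tori, with $j>r$ and with every $c_i$ null--homotopic.

If $r=0$ the action is good. If $r>0$, Lemma~\ref{lem:surgery} presents $X$ as
the result of surgery on $r$ principal orbits in a manifold $X'$ which still has
a fixed point. Since $\pi_1(X')=\Gamma$, these $r$ orbits and the orbits
$c_1,\dots,c_r$ are all null--homotopic in $X'$. Homotopic links in a
4--manifold are isotopic. So $X$ is diffeomorphic to the result of surgery on
$c_1,\dots,c_r\subset X'$, with some framings.

By \eqref{eq:slice}, the action on the boundary of a neighborhood of $c_i$ is
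$\alpha_{\beta_i,m_i}$. By \eqref{eq:twist}, it extends over the new
$S^2\times D^2$ as $\alpha_{\beta_i,m_i}$ or $\alpha_{\beta_i+m_i,m_i}$,
according to the framing. The torus through $c_i$ is cut open and capped by the
two polar disks, so it becomes a sphere, and no new torus appears. Thus in all
cases $X$ has an action with a fixed point and no exceptional tori.

This action is good. If $X$ were not psc, part (1) would show that all its
weights are odd and that $\pi_1(X)$ is not virtually free. By
Theorem~\ref{thm:reduce}(c), $X$ would have a reduced action without exceptional
tori, and so would be spin by Lemma~\ref{lem:spin}(a). This contradicts our
hypothesis, and proves (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
Let the circle act on the second factor of $T^3\times S^1$. Let $X$ be the result
of surgery on an orbit, using the framing which differs from the product framing
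by $\tau$. (This is the twisted spin of $T^3$.) By \eqref{eq:twist} the action
extends over $S^2\times D^2$ as $\alpha_{1,1}$. It is semifree, with two fixed
points of weights $(1,1)$. We have $\pi_1(X)=\Z^3$, $\chi(X)=2$ and
$\sigma(X)=0$, so $b_+(X)=3$. By Lemma~\ref{lem:spin}(a), $X$ is spin, and
Theorem~\ref{thm:general}(2) applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:top}]
Under either hypothesis there is a fixed point. By Theorems~\ref{thm:main} and
\ref{thm:reduce}(c) we may assume that the action is reduced. Then
$\sigma(X)=0$, so the second hypothesis holds and there are at least four fixed
points. By Lemma~\ref{lem:surgery}, $X$ arises by surgery on one principal orbit
in a manifold $X'$ which has a fixed point and the same defects. By
Lemma~\ref{lem:spin}(b), the universal cover of $X'$ is not spin. So $w_2(X')$ is
nonzero on some immersed sphere.

The orbit is null--homotopic in $X'$, and sweeping it across this sphere is an
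isotopy that changes its framing (see \cite[Section 5.2]{GS} and the proof of
\cite[Theorem 1.5]{Wie}). The two surgeries therefore give diffeomorphic
manifolds. By Lemma~\ref{lem:surgery}, $X$ has an action with a fixed sphere, and
Theorem~\ref{thm:W} finishes the proof.
\end{proof}

It remains to prove the obstruction used above. The argument is that of
\cite{Bol,BD}, in the form we need.

\begin{lemma}\label{lem:index}
Let $Z$ be a closed spin 4--manifold and $N$ a closed oriented aspherical
3--manifold. Let $\varphi\colon Z\to N$ be continuous, and smooth over a
neighborhood of a regular value $y$. If $\varphi^{-1}(y)$ is a circle with the
nonbounding spin structure, then $Z$ is not psc.
\end{lemma}

\begin{proof}
Put $\Lambda=\pi_1(N)$, so that $N=B\Lambda$, and consider the class
$\varphi_*[Z]\in KO_4(N)$. Collapsing the complement of a small ball about $y$
gives a homomorphism
\[
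KO_4(N)\longrightarrow\widetilde{KO}_4(S^3)\cong KO_1(\mathrm{pt})=\Z_2 .
\]
By the Pontryagin--Thom construction, it sends $\varphi_*[Z]$ to the image of
$[\varphi^{-1}(y)]$ under the isomorphism
$\Omega_1^{\rm spin}\to KO_1(\mathrm{pt})$. Hence $\varphi_*[Z]\neq0$.

Rosenberg's theorem \cite{Ros} states that if $Z$ is psc, then $\varphi_*[Z]$
lies in the kernel of the real assembly map
$KO_4(B\Lambda)\to KO_4(C^*_r\Lambda)$. Given geometrization, the Baum--Connes
conjecture holds for fundamental groups of orientable 3--manifolds \cite{MOP},
and the complex form of the conjecture for a group implies the real form
\cite{BK}. As $\Lambda$ is torsion free, the assembly map is therefore injective.
So $Z$ is not psc.
\end{proof}

\end{document}
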